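\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sch}{\mathfrak S}

\begin{document}

\title[Schr\"odinger with a potential in the limiting class]
{Bound states and loss of uniqueness for the Schr\"odinger equation
with a potential in $L^\infty_tL^{n/2}_x$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract.}
{\em We consider the Schr\"odinger equation with a large real potential $V(t,x)$ subject only to integrability conditions. In dimension $n\ge5$ we prove a bound of Cwikel--Lieb--Rozenblum type for arbitrary time dependence: a unitary evolution is asymptotically free on a subspace of $L^2$ of codimension at most $C\|V\|^n_{L^\infty_tL^{n/2}_x}$, and the supremum in time can be replaced by an average. Except for one pair, we determine the exponents for which scattering holds throughout $L^r_tL^s_x$. We also answer a question of D'Ancona, Pierfelice and Visciglia. For $n\ge2$ the equation is ill posed in $L^2$ in every supercritical class $L^r_tL^s_x$, and even in $L^\infty_tL^{n/2}_x$, where a nonzero continuous solution can have zero initial data.}

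\section{Introduction}

This paper concerns the linear equation
\begin{equation}\label{eq}
i\partial_tu+\Delta u=V(t,x)u,\qquad x\in\R^n,
\end{equation}
with a real potential which is large and depends on time in an arbitrary way. Such potentials appear whenever a nonlinear equation is read as a linear one. In that situation one often knows nothing about $V$ beyond the size of a Lebesgue norm.

Call a pair $(r,s)\in[1,\infty]^2$ \emph{critical}, \emph{supercritical} or \emph{subcritical} according as $\frac1r+\frac n{2s}$ is equal to, larger than or smaller than $1$. D'Ancona, Pierfelice and Visciglia \cite{DPV}, who write the complex conjugate equation, proved the following for $n\ge2$. If $V\in L^r_tL^s_x$ for a critical pair with $r<\infty$, then \eqref{eq} is well posed in $L^2$ and all the global Strichartz estimates hold, whatever the size of $V$. They also gave counterexamples to the estimates off the critical line. Their work leads to two questions.

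The first is about the limiting pair $(\infty,n/2)$. This class contains static wells, so some solutions do not disperse. For static potentials and $n\ge3$, the Cwikel--Lieb--Rozenblum bound \cite{Cw,Li,Ro} says that there are at most $C\int|V|^{n/2}$ negative eigenvalues. Does a bound of this kind survive when the wells may move, shrink, spread and split? The second question, raised in \cite[Remark 1.5]{DPV}, is whether the equation is well posed for supercritical pairs.

Most of the literature on the first question uses smallness \cite{RS} or a special structure in time. Periodic potentials are treated in \cite{Ya,GJY}, and in the class $L^{n/2}$, under spectral assumptions, by Goldberg \cite{Go}. Wells moving on straight lines are treated in \cite{Gr,RSS}, perturbations of a static well in \cite{Be}, and localized quasiperiodic potentials in dimension $n\ge5$ by Soffer and Wu \cite{SW}. For general time dependence one can separate a free wave from a remainder; see the survey \cite{So}. Yafaev \cite{Yaf} showed that the remainder may spread out without scattering. These works do not bound the number of non-scattering states by a Lebesgue norm of $V$.

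We write $\|\cdot\|_p$ for the norm of $L^p(\R^n)$ and $L^rL^s$ for $L^r_tL^s_x$. All potentials are real.

\begin{definition}
A \emph{solution} of \eqref{eq} on an interval $I$ is a weakly continuous function $u:I\to L^2$ such that $Vu\in L^1_{\rm loc}(I;L^m)$ for some $m\in[1,2]$ and, as tempered distributions,
\begin{equation}\label{duh}
e^{-it_2\Delta}u(t_2)-e^{-it_1\Delta}u(t_1)=-i\int_{t_1}^{t_2}e^{-it\Delta}V(t)u(t)\,dt,\qquad t_1,t_2\in I.
\end{equation}
We call $V$ \emph{unitary} if there is a strongly continuous family of unitary operators $U(t)$, $t\ge0$, with $U(0)=1$, such that $U(\cdot)f$ is a solution for every $f\in L^2$. The space of \emph{bound states} of this family is
\[
\mathcal B=\{f\in L^2:\ e^{-it\Delta}U(t)f\rightharpoonup0\text{ as }t\to\infty\}.
\]
\end{definition}

Being unitary is a qualitative condition, local in time. It holds if, on each bounded time interval, $V$ is bounded or satisfies the hypothesis of \cite[Theorem 1.1]{DPV}. Our main result is the following.

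\begin{theorem}\label{th1}
Let $n\ge5$ and $1<r<\infty$. Let $V\in L^r_{\rm loc}([0,\infty);L^{n/2})$ be unitary, and assume that
\[
A:=\limsup_{T\to\infty}\Big(\frac1T\int_0^T\|V(t)\|_{n/2}^r\,dt\Big)^{1/r}<\infty .
\]
Then
\begin{equation}\label{clr}
\dim\mathcal B\le C(n,r)\,A^n .
\end{equation}
For every $f\in L^2$ there is $g\in L^2$ such that, with $f_b$ the orthogonal projection of $f$ on $\mathcal B$,
\begin{equation}\label{ac}
\|U(t)f-e^{it\Delta}g-U(t)f_b\|_2\to0\qquad(t\to\infty).
\end{equation}
In particular, $\dim\mathcal B\le C(n)\|V\|^n_{L^\infty L^{n/2}}$.
\end{theorem}

\begin{remark}
There is no assumption of localization, sign or regularity, and no spectral condition. For example, the theorem covers finite sums of wells $\lambda_j(t)^{-2}W_j((x-x_j(t))/\lambda_j(t))$, $W_j\in C_0^\infty$, with arbitrary continuous trajectories $x_j$ and scales $\lambda_j>0$. The bound does not depend on $x_j$ or $\lambda_j$. If $A$ is small, every solution scatters, even if $V$ is very large on arbitrarily long time intervals.
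\end{remark}

\begin{remark}
The space $L^{n/2}$ cannot be replaced by weak $L^{n/2}$, since $-\Delta-c(1+|x|^2)^{-1}$ has infinitely many eigenvalues for large $c$. Static potentials also show that the exponent in \eqref{clr} cannot be smaller than $n/2$. We do not know the optimal exponent, nor whether the theorem is true for $n=3,4$.
\end{remark}

\begin{example}
Let $V$ be as in the theorem and periodic, with $U(t+P)=U(t)U(P)$. The isometry $\Omega$ of Lemma \ref{cook} satisfies $U(P)\Omega=\Omega e^{iP\Delta}$. Hence the Floquet operator $U(P)$ has no singular continuous spectrum, and it has at most $CA^n$ eigenvalues, counted with multiplicity. Eigenvalues at thresholds are included.
\end{example}

\begin{example}
Consider a system with any number of components, possibly infinite:
\[
i\partial_tu_j+\Delta u_j=Vu_j,\qquad \rho=\sum_j|u_j|^2,\qquad \mu=\int\rho\,dx<\infty .
\]
For the Hartree equation $V=w*\rho$, with real $w\in L^{n/2}\cap L^\infty$, all solutions are global and $A\le\mu\|w\|_{n/2}$. Thus, for $n\ge5$ and \emph{all} data, there are $N\le C(\mu\|w\|_{n/2})^n$ orthonormal functions $b_l(t)$, constants $c_{jl}$ and $g_j\in L^2$ such that
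\[
\sum_j\Big\|u_j(t)-e^{it\Delta}g_j-\sum_{l=1}^Nc_{jl}b_l(t)\Big\|_2^2\to0 .
\]
In other words, the part of a mixed state which does not radiate has bounded rank. The same holds, with $N\le C\mu^2$, for global Strichartz solutions of the mass critical system $V=\pm\rho^{2/n}$.
\end{example}

Our second result is the counterpart for scattering of \cite[Theorems 1.1 and 1.3]{DPV}. Global Strichartz estimates require a critical pair, but scattering holds in a whole region.

\begin{theorem}\label{th2}
Let $n\ge5$ and $(r,s)\ne(1,n/2)$. The following are equivalent.

(a) For every $V\in L^r([0,\infty);L^s)$ which is bounded on bounded time intervals, and every solution $u$, the function $e^{-it\Delta}u(t)$ converges in $L^2$ as $t\to\infty$.

(b) $r<\infty$, $\ s\ge n/2$ and $\ \frac1r+\frac n{2s}\ge1$.
\end{theorem}

We turn to well posedness. The answer is negative for every supercritical pair. It is negative for the limiting pair as well, so some hypothesis such as unitarity is needed in Theorem \ref{th1}.

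\begin{theorem}\label{th3}
Let $n\ge2$, and let $\mathcal X$ be the set of potentials on $[0,1]\times\R^n$ which belong to $L^\infty L^{n/2}$ and to $L^rL^s$ for every supercritical pair.

(i) There are $V\in\mathcal X$ and a solution $u\in C([0,1];L^2)$, with $Vu\in L^1L^1$, such that $u(0)=0$ and $u(1)\ne0$.

(ii) There are $V\in\mathcal X$ and $f\in L^2$ for which no solution in $C([0,1];L^2)$ has $u(0)=f$.
\end{theorem}

In (i), the potential is at almost every time the sum of at most two translated and rescaled copies of one function in $C_0^\infty$. Mass enters from infinitely small scales, in infinitely many infinitesimal portions. The method of Theorem \ref{th1} limits the number of states that can enter at one instant.

\begin{proposition}\label{prop}
Let $n\ge5$, $1<r<\infty$ and $V\in L^r([0,1];L^{n/2})$. Let $u_1,\dots,u_N$ be solutions which vanish at $t=0$ and are orthonormal for every $t>0$. Then
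\[
N\le C(n,r)\limsup_{T\to0}\Big(\frac1T\int_0^T\|V(t)\|_{n/2}^r\,dt\Big)^{n/r}.
\]
\end{proposition}

The proof of Theorem \ref{th1} pairs the Duhamel formula from the past with the one from the future. This device comes from \cite{CKSTT} and from Tao's work on attractors \cite{Tao}, where the condition $n\ge5$ arises for the same reason. Soffer and Wu \cite{SW} use the compactness of a related operator for localized potentials. We take the trace of the pairing over an orthonormal family and estimate it by the Kato--Seiler--Simon inequality, as is done for orthonormal Strichartz estimates in \cite{FLLS}. Scale invariance makes the resulting integral diverge logarithmically, and the main point is to remove this divergence. We decompose $V$ into level sets, in the spirit of Keel and Tao \cite{KT}, and choose the time of the pairing by a vector valued maximal inequality. The idea of bringing a solution in from infinitely small scales is known from other nonuniqueness results \cite{De,Ch}. Our building block is a slowed down version of the pseudoconformal example in \cite{DPV}.

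\section{Proof of Theorem \ref{th1}}

We denote by $\Sch^p$ the Schatten classes on $L^2$, and by $\mathcal M$ the uncentered maximal function on $\R$. We use two known inequalities. The first is
\begin{equation}\label{kss}
\|f\,e^{it\Delta}g\|_{\Sch^p}\le(4\pi|t|)^{-n/p}\|f\|_p\|g\|_p,\qquad 2\le p\le\infty,
\end{equation}
where $f,g$ act by multiplication. For $p=2$ it follows from the explicit kernel, for $p=\infty$ it is trivial, and the other cases follow by interpolation; cf.\ \cite[Theorem 4.1]{Si}. The second is the Fefferman--Stein inequality \cite{FS}: for $1<q<\infty$ and $\beta>0$,
\begin{equation}\label{fs}
\Big|\Big\{\Big(\sum_k(\mathcal Mf_k)^q\Big)^{1/q}>\beta\Big\}\Big|\le\frac{C_q}\beta\int\Big(\sum_k|f_k|^q\Big)^{1/q}dt .
\end{equation}

\subsection{The wave operator}

\begin{lemma}\label{cook}
Let $V$ be unitary, and suppose $\int_1^\infty t^{-n/p}\|V(t)\|_p\,dt<\infty$ for some $p\ge2$. Then the strong limit $\Omega=\lim_{t\to\infty}U(t)^*e^{it\Delta}$ exists. It is an isometry with range $\mathcal B^\perp$, and \eqref{ac} holds.
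\end{lemma}

\begin{proof}
This is Cook's argument. Let $\varphi$ be a Schwartz function and $1\le t_1<t_2$. Test \eqref{duh} with $\varphi$ and take the supremum over all solutions $U(\cdot)f$ with $\|f\|_2=1$. By the dispersive estimate,
\[
\|U(t_2)^*e^{it_2\Delta}\varphi-U(t_1)^*e^{it_1\Delta}\varphi\|_2\le\int_{t_1}^{t_2}\|Ve^{it\Delta}\varphi\|_2\,dt\le C_\varphi\int_{t_1}^{t_2}t^{-n/p}\|V\|_p\,dt .
\]
So $\Omega$ exists and is isometric. The vector $\Omega^*f$ is the weak limit of $e^{-it\Delta}U(t)f$, hence $\ker\Omega^*=\mathcal B$. Writing $f=\Omega g+f_b$ gives \eqref{ac}.
\end{proof}

The hypothesis of the lemma holds with $p=n/2$ when $A<\infty$. It remains to prove \eqref{clr}.

\subsection{A double Duhamel formula}\label{dd}

Let $2\le p<\infty$, $0<2T\le b$ and $V\in L^1([0,b];L^p)$. Let $u_1,\dots,u_N$ be solutions on $[0,b]$ which are orthonormal for each $t\in(0,b]$. Let $\bu(t):\mathbb C^N\to L^2$ be the operator with columns $u_j(t)$, and put $\bv(t)=e^{-it\Delta}\bu(t)$. On $(0,b]$ the columns of $\bv$ are weakly continuous and have constant norm, so they are continuous.

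For an interval $J=[t_1,t_2]$ put $\bv_J=\bv(t_2)-\bv(t_1)$. We shall study
\[
B(J,I)=\tr(\bv_J^*\bv_I),\qquad H(t_0,b)=B([t_0,b],[0,t_0]).
\]
If the $u_j$ are global bound states, then $\bv(t)\rightharpoonup0$ as $t\to\infty$, and therefore
\begin{equation}\label{lim}
\lim_{b\to\infty}H(t_0,b)=-N+\tr(\bv(t_0)^*\bv(0))\longrightarrow-N\qquad(t_0\to\infty).
\end{equation}

If $I$ and $J$ are at positive distance, then
\begin{equation}\label{bil}
B(J,I)=\int_J\int_I\tr\big[(V\bu)(t)^*e^{i(t-t')\Delta}(V\bu)(t')\big]\,dt'\,dt .
\end{equation}
Here the trace is a sum of $N$ pairings between $L^m$ and $L^{m'}$, with $\frac1m=\frac12+\frac1p$. To prove \eqref{bil}, apply $e^{\delta\Delta}$ to \eqref{duh}. The integrals then converge in $L^2$, and Fubini's theorem applies. Now let $\delta\to0$, using $Vu_j\in L^1L^m$ and the $L^m\to L^{m'}$ dispersive estimate. By \eqref{kss} and H\"older's inequality for Schatten norms,
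\begin{equation}\label{crude}
|B(J,I)|\le N^{1-1/p}\int_J\int_I|t-t'|^{-n/p}\|V(t)\|_p\|V(t')\|_p\,dt'\,dt .
\end{equation}

Fix $t_0\in(T/2,T)$. For $\tau=2^{-j}T$, $j\ge0$, consider the following intervals, all intersected with $[0,b]$:
\begin{align*}
J_\tau&=[t_0+\tfrac\tau2,t_0+\tau],&I_\tau&=[t_0-\tau,t_0],\\
J'_\tau&=[t_0,t_0+\tfrac\tau2],&I'_\tau&=[t_0-\tau,t_0-\tfrac\tau2].
\end{align*}
The two intervals of each pair lie in $[0,2T]\cap[t_0-\tau,t_0+\tau]$, at distance at least $\tau/2$. Since $\bv$ is continuous at $t_0$, we have $B([t_0,t_0+\tau],I_\tau)\to0$ as $\tau\to0$. A telescoping sum gives
\begin{equation}\label{tele}
H(t_0,b)=B([t_0+T,b],[0,t_0])+\sum_\tau\big(B(J_\tau,I_\tau)+B(J'_\tau,I'_\tau)\big).
\end{equation}
In the first term $t-t'\ge t/2$, so \eqref{crude} yields
\begin{equation}\label{far}
|B([t_0+T,b],[0,t_0])|\le CN^{1-1/p}\int_0^T\|V\|_p\,dt\int_T^bt^{-n/p}\|V\|_p\,dt .
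\end{equation}
When $p=n/2$, the bound \eqref{crude} has the same size for every $\tau$ and cannot be summed. The next result overcomes this.

\subsection{The main estimate}

\begin{proposition}\label{main}
In the setting of Section \ref{dd}, let $n\ge5$, $p=n/2$ and $1<r<2$. Suppose that
\begin{equation}\label{avg}
\frac1S\int_0^S\|V(t)\|_{n/2}^r\,dt\le a^r\qquad\text{for }T\le S\le b .
\end{equation}
Then there is $t_0\in(T/2,T)$, depending only on $a$ and on the restrictions of $V$ and $\bu$ to $[0,2T]$, such that
\[
|H(t_0,b)|\le C(n,r)\,a^2N^{1-2/n}.
\]
\end{proposition}

\begin{proof}
By \eqref{avg} and a dyadic splitting of $[T,b]$, the right hand side of \eqref{far} is at most $Ca^2N^{1-2/n}$. We estimate the sum in \eqref{tele} in four steps.

\emph{Step 1: level sets.} For $k\in\mathbb Z$ let $h_k(t)$ be the value at $2^{kn}$ of the decreasing rearrangement of $|V(t,\cdot)|$. Set
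\[
E_k(t)=\{x:\ h_{k+1}(t)<|V(t,x)|\le h_k(t)\},\qquad V_k=V1_{E_k}.
\]
The sets $E_k(t)$ are disjoint, $V=\sum V_k$ almost everywhere, and
\[
|E_k(t)|\le2^{(k+1)n},\qquad\sum_k(4^kh_k(t))^{n/2}\le C\|V(t)\|_{n/2}^{n/2}.
\]
Define
\[
\nu_k(t)=\frac1N\sum_{j=1}^N\int_{E_k(t)}|u_j|^2dx,\qquad d_k=4^kh_k\,\nu_k^{\frac12-\frac2n}.
\]
Since $\sum_k\nu_k\le1$, H\"older's inequality with exponents $\frac n4$ and $\frac n{n-4}$ gives
\begin{equation}\label{dk}
\sum_kd_k(t)^2\le C\|V(t)\|_{n/2}^2 .
\end{equation}

\emph{Step 2: choice of $t_0$.} Apply \eqref{fs} to $f_k=d_k^r1_{[0,2T]}$ with $q=2/r>1$. By \eqref{dk} and \eqref{avg}, the integral on the right is at most $CTa^r$. Taking $\beta$ to be a large multiple of $a^r$, we find $t_0\in(T/2,T)$ such that
\begin{equation}\label{delta}
\sum_k\delta_k^2\le Ca^2,\qquad\text{where }\delta_k=(\mathcal Mf_k(t_0))^{1/r}.
\end{equation}

\emph{Step 3: interaction of two level sets.} Put
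\[
\kappa_{kl}(t,t')=\tr\big[(V_k\bu)(t)^*e^{i(t-t')\Delta}(V_l\bu)(t')\big].
\]
The operator $V_k\bu$ has norm at most $h_k$, because the $u_j$ are orthonormal. Its Hilbert--Schmidt norm is at most $h_k\sqrt{N\nu_k}$. Hence, for $2\le q\le\infty$,
\[
\|V_k\bu\|_{\Sch^{2q'}}\le h_k(N\nu_k)^{1/(2q')}.
\]
Let $0\le\theta\le5/2$ and $q=n/\theta$. Then $q\ge2$, since $n\ge5$, and $\frac1{2q'}\ge\frac12-\frac2n$. Apply H\"older's inequality with exponents $2q',q,2q'$, and \eqref{kss} to the middle factor $1_{E_k(t)}e^{i(t-t')\Delta}1_{E_l(t')}$. Since $\nu_k,\nu_l\le1$, we obtain
\begin{equation}\label{kappa}
|\kappa_{kl}(t,t')|\le CN\,4^{-k-l}d_k(t)d_l(t')\Big(\frac{2^{k+l}}{N^{1/n}|t-t'|}\Big)^\theta .
\end{equation}

Fix $\tau$, and let $(J,I)$ be one of the two corresponding pairs in \eqref{tele}. Put
\[
B_{kl}=\int_J\int_I\kappa_{kl}\,dt'\,dt,\qquad\alpha_k=2^k(N^{1/n}\tau)^{-1/2}.
\]
By \eqref{bil} and dominated convergence in $L^1L^m$, we have $|B(J,I)|\le\sum_{k,l}|B_{kl}|$. The integrals of $d_k^r$ over $I$ and $J$ are at most $2\tau\delta_k^r$. So \eqref{kappa} with $\theta=5/2$ gives
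\begin{equation}\label{B1}
|B_{kl}|\le CN^{1-2/n}\delta_k\delta_l\,(\alpha_k\alpha_l)^{1/2}.
\end{equation}

For a second bound, write $B_{kl}=\tr(X_k^*Y_l)$, where
\[
X_k=\int_Je^{-it\Delta}V_k\bu\,dt,\qquad Y_l=\int_Ie^{-it\Delta}V_l\bu\,dt .
\]
We have $\|X_k\|_{\Sch^2}^2=\int_J\int_J\kappa_{kk}$. Let $\theta_0=1-1/r\in(0,\frac12)$. For $\theta\in\{0,\theta_0\}$ the function $|t|^{-\theta}$ is locally in $L^{r'/2}$, so Young's inequality gives
\[
\int_J\int_Jd_k(t)d_k(t')|t-t'|^{-\theta}\,dt'\,dt\le C\tau^{2-\theta}\delta_k^2 .
\]
By \eqref{kappa}, therefore,
\[
\|X_k\|_{\Sch^2}\le CN^{\frac12-\frac1n}\delta_k\,\alpha_k^{-2}\min(1,\alpha_k^{\theta_0}),
\]
and the same holds for $Y_k$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{B2}
|B_{kl}|\le CN^{1-2/n}\delta_k\delta_l\,(\alpha_k\alpha_l)^{-2}\min(\alpha_k,\alpha_l)^{\theta_0}.
\end{equation}

\emph{Step 4: summation.} Let $x_k=\log\alpha_k$, $\xi=x_k+x_l$ and $\zeta=|x_k-x_l|$. The last factors in \eqref{B1} and \eqref{B2} are, respectively,
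\[
e^{\xi/2}\qquad\text{and}\qquad e^{-2\xi+\theta_0(\xi-\zeta)/2}.
\]
If $\xi\ge0$ we use the second. If $\xi<0$ we use their geometric mean with weights $\frac78$ and $\frac18$, which is at most $e^{3\xi/16-\theta_0\zeta/16}$. In both cases the result is at most $e^{-\eta(|\xi|+\zeta)}$, where $\eta=\theta_0/16$. As $|\xi|+\zeta\ge|x_k|+|x_l|$, and the $x_k$ form an arithmetic progression with step $\log2$, we get
\[
|B(J,I)|\le CN^{1-2/n}\Big(\sum_k\delta_ke^{-\eta|x_k|}\Big)^2\le CN^{1-2/n}\sum_k\delta_k^2e^{-\eta|x_k|}.
\]
The numbers $\delta_k$ do not depend on $\tau$. For fixed $k$, the number $x_k$ increases by $\frac12\log2$ each time $\tau$ is halved. Hence the sum over $\tau$ is at most $CN^{1-2/n}\sum_k\delta_k^2$, and \eqref{delta} finishes the proof.
\end{proof}

\subsection{Conclusion}

By H\"older's inequality we may assume $1<r<2$. Take $N$ orthonormal elements of $\mathcal B$ and let $u_1,\dots,u_N$ be their evolutions. Let $a>A$. For $T$ large, \eqref{avg} holds for every $b$. Proposition \ref{main} then gives $t_0>T/2$, independent of $b$, with $|H(t_0,b)|\le Ca^2N^{1-2/n}$. Let $b\to\infty$ and then $T\to\infty$. By \eqref{lim},
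\[
N\le Ca^2N^{1-2/n},\qquad\text{that is,}\qquad N\le Ca^n .
\]
Letting $a\downarrow A$ proves Theorem \ref{th1}.

The proof of Proposition \ref{prop} is the same. Let $a^n$ exceed the upper limit in its statement, and fix $b$ so small that the inequality in \eqref{avg} holds for all $S\le b$. Weak continuity and $\bv(0)=0$ give
\[
H(t_0,b)=-N+\tr(\bv(b)^*\bv(t_0))\to-N\qquad(t_0\to0).
\]
It suffices to let $T\to0$ in Proposition \ref{main}.

\section{Proof of Theorem \ref{th2}: sufficiency}

Assume (b). Since $V$ is bounded on bounded time intervals, it is unitary and solutions are unique. There are three cases.

If $(r,s)$ is critical, the global Strichartz estimates of \cite[Theorem 1.1]{DPV} and H\"older's inequality put $Vu$ in a dual Strichartz space on $[0,\infty)$. So \eqref{duh} converges in $L^2$.

If $s=n/2$, then $1<r<\infty$ and $A=0$. Theorem \ref{th1} gives $\mathcal B=\{0\}$.

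In the remaining case $n/2<s<\infty$ and $\epsilon:=\frac1r+\frac n{2s}-1>0$. Let $K=\|V\|_{L^rL^s}$. H\"older's inequality gives
\[
\int_0^{2T}\|V\|_s\,dt\le CKT^{1-1/r},\qquad\int_T^\infty t^{-n/s}\|V\|_s\,dt\le CKT^{1-1/r-n/s}.
\]
So Lemma \ref{cook} applies with $p=s$, and we must show that $\mathcal B=\{0\}$. Otherwise we use Section \ref{dd} with $p=s$ and $N=1$. The weak $(1,1)$ inequality provides $t_0\in(T/2,T)$ at which the maximal function of $\|V\|_s1_{[0,2T]}$ is at most $CKT^{-1/r}$. By \eqref{crude}, \eqref{tele} and \eqref{far},
\[
|H(t_0,b)|\le CK^2T^{-2\epsilon}+CK^2T^{-2/r}\sum_\tau\tau^{2-n/s}\le CK^2T^{-2\epsilon}.
\]
This contradicts \eqref{lim} as $T\to\infty$.

\section{Proof of the counterexamples}

\subsection{A well of variable size}

Let $n\ge2$. Fix a radial $W\in C_0^\infty$, supported in the unit ball, such that the lowest eigenvalue of $-\Delta+W$ is $-1$. A suitable multiple of a negative bump function will do. Let $\psi$ be the positive normalized ground state, a radial Schwartz function. Write
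\[
W_{\lambda,y}=\lambda^{-2}W\Big(\frac{x-y}\lambda\Big),\qquad\psi_{\lambda,y}=\lambda^{-n/2}\psi\Big(\frac{x-y}\lambda\Big),
\]
so that $\|W_{\lambda,y}\|_s=\lambda^{n/s-2}\|W\|_s$. Given a smooth $\lambda(t)>0$, choose $\theta(t)$ with $\dot\theta=\lambda^{-2}$ and put
\[
z=\psi_{\lambda,y}\exp\Big(\frac{i\dot\lambda}{4\lambda}|x-y|^2+i\theta\Big).
\]
A direct computation gives $(i\partial_t+\Delta-W_{\lambda,y})z=-\frac{\ddot\lambda}{4\lambda}|x-y|^2z$. Consequently
\begin{equation}\label{err}
\|(i\partial_t+\Delta-W_{\lambda,y})z\|_2\le C\lambda|\ddot\lambda|,\qquad\|z-e^{i\theta}\psi_{\lambda,y}\|_2\le C\lambda|\dot\lambda| .
\end{equation}
If $V$ is bounded, with unitary propagator $U(t_2,t_1)$, Duhamel's formula gives, for any $C^1$ function $Z(t)$ with values in the Schwartz class,
\begin{equation}\label{comp}
\|U(t_2,t_1)Z(t_1)-Z(t_2)\|_2\le\int_{t_1}^{t_2}\|(i\partial_t+\Delta-V)Z\|_2\,dt .
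\end{equation}

\subsection{Proof of Theorem \ref{th2}: necessity}

If (b) fails, take $V=W_{\lambda(t),0}$ with
\begin{itemize}
\item $\lambda=1$, if $r=\infty$;
\item $\lambda=e^{-t}$, if $s<n/2$;
\item $\lambda=\sqrt{t+2}/\log(t+2)$, if $r<\infty$ and $(r,s)$ is subcritical.
\end{itemize}
The last choice is a spreading state of the kind found in \cite{Yaf}. In each case $V\in L^rL^s$, $\int_0^\infty\lambda|\ddot\lambda|\,dt<\infty$ and $\lambda/t\to0$. By \eqref{err} and \eqref{comp}, $u(t)=\lim_{t'\to\infty}U(t,t')z(t')$ is a solution of norm one with $\|u(t)-z(t)\|_2\to0$. For a Schwartz function $\varphi$,
\[
|\langle z(t),e^{it\Delta}\varphi\rangle|\le C_\varphi\|z(t)\|_1t^{-n/2}\le C_\varphi(\lambda/t)^{n/2}\to0 .
\]
So $e^{-it\Delta}u(t)$ tends to zero weakly but not in norm, and (a) fails.

\subsection{Solutions born at a point}

Let $\mathcal P$ be the class of potentials on a compact time interval with these properties:
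\begin{itemize}
\item at each time, $V$ is a sum of at most two wells $W_{\lambda,y}$ with $\lambda\le1$;
\item $V\in L^rL^s$ for all supercritical pairs, and in particular $V\in L^1L^2$;
\item there is a finite set $\Sigma$ of \emph{singular times}, not containing the right endpoint, such that for each $\delta>0$ the potential is bounded outside $\bigcup_{\sigma\in\Sigma}(\sigma,\sigma+\delta)$.
\end{itemize}
Such a potential has a forward propagator $U(t_2,t_1)$, $t_1\le t_2$, made of isometries. Indeed, for $\sigma\in\Sigma$ and $t$ slightly larger than $\sigma$, set
\[
U(t,\sigma)\varphi=\lim_{\delta\downarrow0}U(t,\sigma+\delta)e^{i\delta\Delta}\varphi .
\]
For Schwartz $\varphi$ the limit exists by \eqref{comp}, because $\|Ve^{it\Delta}\varphi\|_2\le C_\varphi\|V\|_2$. We extend by density, and then by composition. Inequality \eqref{comp} remains valid. Apply it to free waves and use density again: for each $f\in L^2$, uniformly in $V\in\mathcal P$,
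\begin{equation}\label{short}
\sup_{t_1\le t\le t_1+h}\|U(t,t_1)f-f\|_2\to0\quad\text{as}\quad h+\int_{t_1}^{t_1+h}\|V\|_2\,dt\to0 .
\end{equation}
Thus $U(\cdot,t_1)f$ is continuous. It is a solution, since $Vu\in L^1L^1$ and \eqref{duh} passes to the singular times by continuity.

A \emph{birth} at $\sigma\in\Sigma$ is a function $b$ such that
\begin{itemize}
\item $b(t)=0$ for $t\le\sigma$, and $b(t_2)=U(t_2,t_1)b(t_1)$ for $\sigma<t_1\le t_2$;
\item for some $y$, $\theta(h)$ and $\lambda(h)$, with $\lambda(h)^2/h\to0$ as $h\downarrow0$,
\begin{equation}\label{birth}
\|b(\sigma+h)-e^{i\theta(h)}\psi_{\lambda(h),y}\|_2\to0\qquad(h\downarrow0).
\end{equation}
\end{itemize}
A birth has norm one after $\sigma$, and $b(t)\rightharpoonup0$ as $t\downarrow\sigma$. Hence it is a solution on the whole interval, continuous except at $\sigma$. The notion is invariant under translations, parabolic rescaling and multiplication by a phase.

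To produce births, fix a smooth $\ell:(0,\infty)\to(0,1]$ with $\ell(t)=\sqrt t/\log(1/t)$ near $0$ and $\ell(t)=1$ for $t\ge1$. Then $\int\ell|\ddot\ell|\,dt<\infty$, and $\ell\dot\ell$ and $\ell^2/t$ tend to zero at $0$. Also $\int_0^1\ell^{(n/s-2)r}dt<\infty$ for every supercritical pair with $r<\infty$. So $V_0=W_{\ell(t),0}$ belongs to $\mathcal P$ on $[0,1]$, with $\Sigma=\{0\}$. Take $\lambda=\ell$ in the definition of $z$. By \eqref{err} and \eqref{comp},
\[
u_0(t)=\lim_{t'\downarrow0}U(t,t')z(t')
\]
exists and is a birth at $0$.

This already proves Theorem \ref{th3}(ii). Take the potential $V_0(1-t)$ and $f=\overline{u_0(1)}$. The potential is bounded on $[0,t]$ for each $t<1$, so the only solution on $[0,1)$ is $\overline{u_0(1-t)}$. It has norm one and tends weakly to zero as $t\to1$.

\subsection{Splitting a birth}

To obtain a continuous solution we repeatedly replace one birth by two smaller ones.

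\begin{lemma}\label{two}
For every $\epsilon>0$ there is $G\in\mathcal P$ on an interval $[0,T_*]$, with exactly two singular times and births $b_+,b_-$ at these times, such that
\[
\Big\|\frac{b_+(T_*)+b_-(T_*)}{\sqrt2}-\psi\Big\|_2\le\epsilon .
\]
\end{lemma}

\begin{proof}
We create two wells, one after the other, and then merge their ground states by tunnelling. Let $\kappa$ be small and $D$ large. Put $y_\pm=\pm De_1$ and $\psi_\pm=\psi_{1,y_\pm}$. Define
\[
G=W_{\ell(\kappa t),y_+}1_{t>0}+W_{\ell(\kappa t-1),y_-}1_{t>1/\kappa},
\]
and let $z_\pm$ be the functions $z$ attached to the two wells. As above, they determine births $b_+$ at $0$ and $b_-$ at $1/\kappa$.

Up to the time $t_1=2/\kappa$, the errors \eqref{err} have total integral $O(\kappa)$. There are two further errors, both on $(1/\kappa,t_1)$:
\begin{align*}
\|W_{\ell(\kappa t-1),y_-}z_+\|_2&\le\|W_{\ell(\kappa t-1),y_-}\|_2\sup_{|x|\ge2D-1}\psi,\\
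\|W_{1,y_+}z_-\|_2&\le\|W\|_\infty\|\psi\|_{L^2(|x|\ge2D-1)}.
\end{align*}
For fixed $\kappa$, their integrals tend to zero as $D\to\infty$. Choose $\kappa$, then $D$, and adjust the phases of the births. By \eqref{comp} we can arrange that
\begin{equation}\label{ready}
\|b_\pm(t_1)-e^{\pm i\pi/4}\psi_\pm\|_2\le\epsilon/4 .
\end{equation}

For $t\ge t_1$ the Hamiltonian is $H_D=-\Delta+W_{1,y_+}+W_{1,y_-}$. Let $E_e,E_o$ be the bottom of its spectrum on functions even, respectively odd, in $x_1$. Testing with $\psi_+\pm\psi_-$ gives $E_e,E_o\le-1+o(1)$ as $D\to\infty$. So they are eigenvalues, with real normalized eigenfunctions $\phi_e,\phi_o$. The identity
\[
\phi=-(-\Delta-E)^{-1}(W_{1,y_+}+W_{1,y_-})\phi
\]
shows that these are bounded in $H^2$ and decay exponentially away from the wells, uniformly in $D$. Each local limit of $\sqrt2\,\phi(\cdot+y_+)$ is thus a normalized eigenfunction of $-\Delta+W$ with eigenvalue at most $-1$, and must be $\pm\psi$. With suitable signs, we have in $L^2$
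\[
\phi_e=\frac{\psi_++\psi_-}{\sqrt2}+o(1),\qquad\phi_o=\frac{\psi_+-\psi_-}{\sqrt2}+o(1).
\]
The ground state of $H_D$ is simple and positive, so $E_e<E_o$. Let $t_2=\frac\pi2(E_o-E_e)^{-1}$. Then
\begin{align*}
e^{-it_2H_D}\,\frac{e^{i\pi/4}\psi_++e^{-i\pi/4}\psi_-}{\sqrt2}
&=e^{-it_2H_D}\,\frac{\phi_e+i\phi_o}{\sqrt2}+o(1)\\
&=e^{-it_2E_e}\psi_++o(1).
\end{align*}
Take $D$ large and $T_*=t_1+t_2$. The lemma follows from \eqref{ready}, after a translation and a change of phase.
\end{proof}

\begin{lemma}\label{replace}
Let $V\in\mathcal P$ on $[0,1]$ have a birth $b_\rho$ at each $\rho\in\Sigma$. Fix $\sigma\in\Sigma$ and $\epsilon>0$. For all small $h$, one can change $V$ on $J=[\sigma,\sigma+h]$ so as to obtain $\tilde V\in\mathcal P$ with the following properties.

(a) The singular time $\sigma$ is replaced by two singular times in the interior of $J$, with births $b_\pm$, and
\[
\Big\|\frac{b_+(t)+b_-(t)}{\sqrt2}-b_\sigma(t)\Big\|_2\le\epsilon\qquad\text{for }t\notin J .
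\]

(b) At every other $\rho\in\Sigma$ there is a birth $\tilde b_\rho$ for $\tilde V$, with $\sup_t\|\tilde b_\rho-b_\rho\|_2\le\epsilon$.

(c) As $h\to0$, $\|\tilde V-V\|_{L^rL^s}\to0$ for each supercritical pair with $r<\infty$.
\end{lemma}

\begin{proof}
Take $G$ and $T_*$ from Lemma \ref{two}, with $\epsilon/2$ in place of $\epsilon$. Let $y$, $\theta$ and $\lambda=\lambda(h)$ be as in \eqref{birth} for $b_\sigma$. For small $h$ we have $\lambda\le1$ and $T_*\lambda^2<h$, and $J$ contains no other singular time. Put $t_*=\sigma+h-T_*\lambda^2$. On $J$ define
\[
\tilde V(t,x)=0\quad(t<t_*),\qquad\tilde V(t,x)=\lambda^{-2}G\Big(\frac{t-t_*}{\lambda^2},\frac{x-y}\lambda\Big)\quad(t\ge t_*).
\]
The rescaled copy of $G$ has $L^rL^s$ norm $\lambda^{2(\frac1r+\frac n{2s}-1)}\|G\|_{L^rL^s}$, which tends to zero. The norm of $V$ on $J$ tends to zero as well. This proves (c).

Rescale and translate the two births of $G$, multiply them by $e^{i\theta(h)}$, and continue them forward in time. For small $h$, Lemma \ref{two} and \eqref{birth} give the inequality in (a) at $t=\sigma+h$. It persists afterwards, since the propagators of $V$ and $\tilde V$ then coincide and are isometric. Before $\sigma$ all three functions vanish.

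For $\rho>\sigma$ take $\tilde b_\rho=b_\rho$. For $\rho<\sigma$, continue $b_\rho$ from the time $\sigma$ with the propagator of $\tilde V$. By \eqref{short} and (c) with $(r,s)=(1,2)$, both $b_\rho$ and $\tilde b_\rho$ stay within $o(1)$ of $b_\rho(\sigma)$ on $J$. After $J$ their distance is constant. This proves (b).
\end{proof}

\subsection{Proof of Theorem \ref{th3}(i)}

Enumerate the supercritical pairs with $r<\infty$ and $1/r$, $1/s$ rational, beginning with $(1,2)$. Starting from $V_0$ and $u_0$, we construct $V_k\in\mathcal P$ on $[0,1]$, with a set $\Sigma_k$ of $2^k$ singular times, and solutions
\[
u_k=2^{-k/2}\sum_{\sigma\in\Sigma_k}b_{k,\sigma},
\]
where $b_{k,\sigma}$ is a birth for $V_k$ at $\sigma$.

To pass from $k$ to $k+1$, apply Lemma \ref{replace} to the points of $\Sigma_k$ one after the other. Use very small values of $\epsilon$, and short disjoint intervals $J$ which do not contain $t=1$. On each $J$ the replaced birth changes by at most $1+\sqrt2<3$ in norm, and all other changes are as small as we wish. So we can ensure that
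\[
\sup_t\|u_{k+1}(t)-u_k(t)\|_2\le4\cdot2^{-k/2},\qquad\|u_{k+1}(1)-u_k(1)\|_2\le2^{-k-2}.
\]
We can also ensure that $V_{k+1}=V_k$ outside a set of times of measure $2^{-k}$, and that $\|V_{k+1}-V_k\|_{L^rL^s}\le2^{-k}$ for the first $k+1$ pairs of the enumeration.

For almost every $t$ the sequence $V_k(t)$ is eventually constant. Its limit $V(t)$ is a sum of at most two wells with $\lambda\le1$. Hence $V\in L^\infty L^s$ for $1\le s\le n/2$. Moreover, $V_k\to V$ in $L^rL^s$ for each enumerated pair. By H\"older's inequality, $V$ belongs to $L^rL^s$ for all the remaining supercritical pairs. Thus $V\in\mathcal X$.

The functions $u_k$ converge uniformly in $L^2$ to a function $u$, with $u(0)=0$ and $\|u(1)\|_2\ge1/2$. Each $u_k$ is continuous outside $\Sigma_k$, and its oscillation at a point of $\Sigma_k$ is at most $2\cdot2^{-k/2}$. Therefore $u\in C([0,1];L^2)$. Finally, $V_k\to V$ in $L^1L^2$, so $V_ku_k\to Vu$ in $L^1L^1$ and \eqref{duh} passes to the limit. This proves Theorem \ref{th3}.

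\end{document}
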